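\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[height=22cm,width=15.7cm,hmarginratio={1:1}]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sys}{\operatorname{sys}}

\begin{document}
\title[Masur--Veech random surfaces]{Masur--Veech random Riemann surfaces and their spectral gap}
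\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Riemann surface underlying a Masur--Veech random holomorphic quadratic differential has asymptotically optimal spectral gap: the first positive eigenvalue of its hyperbolic Laplacian tends to $1/4$ in probability as the genus tends to infinity. The proof combines estimates for the Masur--Veech volumes ${\rm Vol}\,\Q_{g,n}$ with a correlation inequality for $L^1$ norms and an integration by parts on the moduli space.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Statements of the results}

Let $\Q_{g,n}$ be the cotangent bundle of the moduli space $\M_{g,n}$. Its fiber $Q(X)$ consists of the quadratic differentials $q$ on $X$ that are holomorphic apart from at most simple poles at the marked points, and it carries the area norm $\|q\|=\int_X|q|$. The symplectic volume element of $\Q_{g,n}$ is the Masur--Veech (MV) volume element, and it gives finite mass to the set $\{\|q\|\le1\}$. For $n=0$, normalizing this mass and forgetting~$q$, we obtain a probability measure $\PP_g$ on~$\M_g$. A surface with law $\PP_g$ will be called an \emph{MV random Riemann surface}. Thus $\PP_g$ is the normalized symplectic (Holmes--Thompson) volume of the Teichm\"uller metric.

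The total volumes ${\rm Vol}\,\Q_{g,n}$ are well understood. Chen--M\"oller--Sauvaget~\cite{CMS} expressed them by Hodge integrals, Kazarian~\cite{K} and Yang--Zagier--Zhang~\cite{YZZ} found recursions for them, and Aggarwal~\cite{A} proved their large genus asymptotics. For the Weil--Petersson (WP) measure, Mirzakhani~\cite{Mi} used information of this kind to describe a typical surface of large genus. Our goal is to do this for the MV measure, and to determine the spectral gap.

We equip $X\in\M_g$ with its hyperbolic metric, and write $0=\la_0<\la_1\le\la_2\le\cdots$ for the eigenvalues of its Laplacian~$\Delta$. The main result is the following theorem.

\begin{theorem}\label{main}
For every $\e>0$ there is $c(\e)>0$ such that, for all sufficiently large~$g$,
\beq
\PP_g\Bigl(\la_1(X)\le\frac14-\e\Bigr)\;\le\;g^{-c(\e)}\,.
\eeq
\end{theorem}

Every closed surface satisfies $\la_1\le\frac14+o(1)$ as $g\to\infty$ (Huber; see~\cite{Bu}). So the constant $1/4$ is optimal, and we have the following corollary.

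\begin{cor}
The first positive eigenvalue of an MV random Riemann surface of genus~$g$ converges to $1/4$ in probability as $g\to\infty$.
\end{cor}

Surfaces of large genus with $\la_1\to1/4$ were first constructed by Hide--Magee~\cite{HM}. For WP random surfaces, Mirzakhani~\cite{Mi} obtained a uniform gap, Wu--Xue~\cite{WX} and Lipnowski--Wright~\cite{LW} obtained $3/16-\e$, and Anantharaman--Monk~\cite{AM} obtained $1/4-\e$; a polynomial rate is given in~\cite{HMT}. The optimal gap is also known for random covers~\cite{MPH} and for random Belyi surfaces~\cite{SW}. These proofs rest on Mirzakhani's integration formula or on random permutations, and neither tool applies to~$\PP_g$. Earlier work on MV random surfaces, such as~\cite{MRR,BRV}, concerns the flat metric. As far as we know, not even a uniform positive lower bound for the hyperbolic $\la_1$ had been established under~$\PP_g$.

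The proof of Theorem~\ref{main} has three parts. The first compares the MV and WP measures. By homogeneity, the density of $\PP_g$ with respect to the WP volume is proportional to
\beq\label{Z}
Z(X)\,:=\,\int_{Q(X)}e^{-\|q\|}\,dq\,,
\eeq
where $dq$ is the Lebesgue measure of the WP inner product. Let $\iota(x)$ be the injectivity radius at $x\in X$. We call a nonincreasing function $\theta:(0,\infty)\to[0,\infty)$ \emph{admissible} if $\theta(r)=O(1/r)$ as $r\to0$ and $\theta(r)\to0$ as $r\to\infty$. The next theorem says that $Z$ is insensitive to deformations at places where $X$ looks like the hyperbolic plane.

\begin{theorem}\label{density}
There is an admissible function $\theta$ such that, for all $g\ge2$, all $X\in\M_g$ and all harmonic Beltrami differentials $\mu$ on~$X$,
\beq
\bigl|d\log Z(\mu)\bigr|\;\le\;\int_X|\mu|\;\theta(\iota)\,dA\,.
\eeq
\end{theorem}

The second part excludes degenerate surfaces, and it is here that the volumes ${\rm Vol}\,\Q_{g,n}$ are used. Let $\sys(X)$ be the length of a shortest closed geodesic. Following Monk--Thomas~\cite{MT}, we also consider the least total boundary length $\tau(X)$ of a pair of pants or one-holed torus with geodesic boundary in~$X$.

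\begin{prop}\label{good}
There is $c_0\in(0,1)$ with the following property. Fix $0<\beta\le1/2$ and put $\delta=g^{-\beta}$. Then, with $\PP_g$-probability $1-O(\delta)$,
\beq\label{goodeq}
\sys(X)\ge2\delta\,,\qquad \tau(X)\ge2c_0\log g\,,\qquad\la_1(X)\ge2\delta^7\,.
\eeq
\end{prop}

The third part is a computation of the WP Laplacian $\Delta_{\rm WP}={\rm div}\,{\rm grad}$ of a small eigenvalue, regarded as a function on~$\M_g$. Informally, on surfaces satisfying~\eqref{goodeq} an isolated eigenvalue $\la<1/4$ has a very small gradient, while
\beq\label{informal}
\Delta_{\rm WP}\,\la\;\approx\;\frac2\pi\,\la\,\sqrt{1-4\la}\,.
\eeq
Since the right-hand side is positive, the divergence theorem shows that such eigenvalues are rare. The precise statement, which allows multiplicities, is Proposition~\ref{drift} below. Excluding outlying eigenvalues by integration by parts is an idea from random matrix theory (see e.g.~\cite{HT}), and the need to discard tangles goes back to Friedman~\cite{F}.

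\begin{remark}
The third part uses nothing about the measure except Theorem~\ref{density} and Proposition~\ref{good}. For the WP measure the former is trivial and the latter is contained in~\cite{Mi,MT}. So Section~\ref{sec4} also gives a short proof of the theorem of Anantharaman--Monk, without the trace formula or expansions in powers of~$1/g$.
\end{remark}

Throughout, $C$ and $c$ are positive constants independent of $g$ and~$X$. Pointwise norms of tensors are hyperbolic, so that $\|q\|=\int_X|q|\,dA$. A Beltrami differential $\mu$ is paired with $q$ by $\re\int\mu q$, and if $\mu$ is harmonic its WP norm is its $L^2$ norm $\|\mu\|_2$. We put $w=\max(1,1/\iota)$. By the collar lemma~\cite{Bu}, $w$ changes by a bounded factor over bounded distances, and the unit ball around a lift of $x$ covers each point of $X$ at most $Cw(x)$ times.

Section~\ref{sec2} treats the integral~\eqref{Z} and contains the proof of Theorem~\ref{density}. Proposition~\ref{good} is proved in Section~\ref{sec3}, and Theorem~\ref{main} in Section~\ref{sec4}.

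\section{The MV density}\label{sec2}

In this section $X$ is a closed surface, and $\EE$ is the expectation for the probability measure $Z(X)^{-1}e^{-\|q\|}dq$ on~$Q(X)$. We first prove a comparison principle, then deduce that this random differential has a universal local limit, and finally prove Theorem~\ref{density}.

An \emph{$L^1$ seminorm} on a finite-dimensional complex vector space $V$ is a limit of finite sums $\sum_k|e_k(q)|$ with $e_k\in V^*$. If $N$ is an $L^1$ norm, we write $\langle\psi\rangle_{V,N}$ for the mean of a function $\psi$ with respect to $e^{-N(q)}dq$.

\begin{lemma}\label{compare}
Let $N$ be an $L^1$ norm and $N'$ an $L^1$ seminorm on~$V$, let $V'\subset V$ be a complex subspace, and let $\psi$ be convex and Lipschitz. Then
\[
\langle\psi\rangle_{V,N+N'}\le\langle\psi\rangle_{V,N}\,,\qquad\langle\psi\rangle_{V',N}\le\langle\psi\rangle_{V,N}\,.
\]
\end{lemma}

\noindent The proof combines Gaussian mixtures with positive association. This device appears in convex geometry~\cite{ENT} and in the study of gradient fields~\cite{Bz}.

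\begin{proof}
The second inequality follows from the first by using $tN'$, where $N'$ has kernel~$V'$, and letting $t\to\infty$. For the first, by approximation and induction we may assume that $N=\sum_{k=1}^m|e_k|$ and $N'=|e|$.

There is a probability density $\nu$ on $(0,\infty)$ with $e^{-|z|}=\int e^{-t|z|^2}\nu(t)\,dt$. Hence the normalized measure $e^{-N}dq$ is a mixture of centered complex Gaussians with covariances $S_\kappa=(\sum_k\kappa_ke_k^*e_k)^{-1}$, where $\kappa\in(0,\infty)^m$ has density proportional to $\det S_\kappa\,\prod_k\nu(\kappa_k)$. We have
\[
\p_{\kappa_j}\p_{\kappa_k}\log\det S_\kappa=|e_jS_\kappa e_k^*|^2\ge0\,.
\]
So this density is log-supermodular, and by the FKG inequality~\cite{KR} an increasing and a decreasing function of $\kappa$ are negatively correlated.

Write $E_\kappa$ for the Gaussian expectation. By Jensen's inequality, the mean of a convex function under a centered Gaussian increases with the covariance. Therefore $E_\kappa\psi$ decreases in~$\kappa$, and
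\[
E_\kappa\bigl(\psi\,e^{-t|e|^2}\bigr)\le E_\kappa\psi\cdot E_\kappa e^{-t|e|^2}\,.
\]
The last factor equals $(1+t\,eS_\kappa e^*)^{-1}$, which increases in~$\kappa$. Averaging over $\kappa$ gives $\langle\psi\,e^{-t|e|^2}\rangle_{V,N}\le\langle\psi\rangle_{V,N}\langle e^{-t|e|^2}\rangle_{V,N}$. Integration against $\nu(t)\,dt$ proves the lemma.
\end{proof}

For $x\in X$, choose a universal covering of $X$ by the unit disc $\DD$ that sends $0$ to~$x$, and write the lift of $q$ as $f_x(z)\,dz^2$. The following proposition is an $L^1$ analogue of Kazhdan's theorem on the convergence of Bergman metrics.

\begin{prop}\label{local}
We have $\EE|q|(x)\le Cw(x)^2$. Moreover, along any sequence $(X,x)$ with $\iota(x)\to\infty$, the random holomorphic function $f_x$ converges in law, and the limit is invariant under $f(z)\mapsto f(e^{i\vartheta}z)$.
\end{prop}

\begin{proof}
Let $\psi$ be a convex Lipschitz function of finitely many Taylor coefficients at~$0$. Let $V_m$ be the space of polynomials of degree less than~$m$, with the norm of $L^1(\DD)$. By Lemma~\ref{compare}, $\langle\psi\rangle_{V_m}$ increases to a limit $\langle\psi\rangle_\DD\le\infty$. This limit does not change when $\psi$ is composed with a rotation. Polynomials are dense among the integrable holomorphic functions on~$\DD$, so $\langle\psi\rangle_V\le\langle\psi\rangle_\DD$ for every finite-dimensional space $V$ of such functions.

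Put $r=\tanh(\iota(x)/2)$, so that $r\DD$ embeds in~$X$. Discarding the integral over the rest of $X$ from $\|q\|$ and using Lemma~\ref{compare}, we obtain
\beq\label{upper}
\EE\,\psi\bigl(r^2f_x(r\,\cdot)\bigr)\le\langle\psi\rangle_\DD\,.
\eeq

For the opposite bound, let $\Theta h\in Q(X)$ be the Poincar\'e series of $h\,dz^2$, where $h\in V_m$. It differs from the push-forward of $1_{r\DD}\,h\,dz^2$ by at most $\int_{\DD\setminus r\DD}|h|$ in $L^1(X)$. So for fixed $m$ and $r\to1$, the norm and the Taylor coefficients of $\Theta h$ converge to those of~$h$. Applying Lemma~\ref{compare} to $\Theta V_m\subset Q(X)$ and then letting $m\to\infty$, we find
\beq\label{lower}
\liminf_{\iota(x)\to\infty}\EE\,\psi(f_x)\ge\langle\psi\rangle_\DD\,.
\eeq

By homogeneity $\EE\|q\|=6g-6$, while $X$ has area $4\pi(g-1)$. Hence every $X$ contains a unit ball on which the expected mass of $q$ is at most~$C$. There are closed surfaces of arbitrarily large systole, so~\eqref{lower} and Cauchy's estimates show that $\langle\psi\rangle_\DD$ is finite. Now~\eqref{upper} with $\psi(f)=|f(0)|$ gives $\EE|q|\le Cw^2$.

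This bound and Montel's theorem make the laws of $f_x$ tight as $\iota(x)\to\infty$. Each Taylor coefficient has bounded first moment. Its law is log-concave, so by Borell's lemma it also has bounded second moment. From~\eqref{upper} and~\eqref{lower} it follows that $\psi$ has mean $\langle\psi\rangle_\DD$ under every limit law. These means determine the law, since a smooth compactly supported function is a difference of convex Lipschitz functions. The proposition is proved.
\end{proof}

We need a better bound in the thin part. The annular cover associated with a closed geodesic of length $\ell$ will always be written as
\beq\label{annulus}
A=\{|\im\zeta|<\pi/2\}/(\zeta\sim\zeta+\ell)\,,\qquad ds=|d\zeta|/\cos(\im\zeta)\,.
\eeq
The lift of $q$ to $A$ is $(a+u(\zeta))\,d\zeta^2$, where $a=a(q)$ is a constant and $u$ has mean zero on horizontal circles.

\begin{lemma}\label{thin}
We have $\EE\sup_{d(x,y)\le2}|q|(y)\le Cw(x)$.
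\end{lemma}

\begin{proof}
By the mean value inequality it suffices to show $\EE|q|(x)\le Cw(x)$, and by Proposition~\ref{local} we may assume that $\iota(x)$ is small. Then $x$ lies in the embedded collar $A'=\{|\im\zeta|\le\pi/2-\ell\}$ of a geodesic of small length~$\ell$, on which $\iota\asymp\ell/\cos(\im\zeta)$. Proposition~\ref{local} gives $\EE|a+u|\le C\ell^{-2}$ on~$A'$. Expanding in Fourier series we get $\EE|u(\zeta)|\le C\ell^{-2}e^{-2\pi d/\ell}$, where $d$ is the Euclidean distance from $\zeta$ to~$\p A'$. Hence, with Euclidean area,
\[
\EE\int_{A'}|u|\le C\,,\qquad\EE|q|(x)\le C+\cos^2(\im\zeta)\,\EE|a|\,.
\]
It remains to show that $\EE|a|\le C/\ell$.

Let $\Theta\in Q(X)$ be the push-forward of $d\zeta^2$ from~$A$. It differs from $1_{A'}d\zeta^2$ by at most $2\ell^2$ in $L^1(X)$, so $|a(\Theta)|\le C$. Let $\sigma$ be the Beltrami differential of modulus one for which $\sigma q\ge0$. Integrating by parts along the linear vector field $q\mapsto a(q)\Theta$ on $Q(X)$ gives
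\[
\EE\,\re\int_X\sigma\,a(q)\Theta=2\re a(\Theta)\le C\,.
\]
On $A'$ we have $\re(\sigma a)\ge|a|-2|u|$. So the left-hand side is at least $(\pi\ell-4\ell^2)\,\EE|a|-C$. The lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
We use the Bers coordinates at~$X$, in which a small harmonic Beltrami differential $\mu$ corresponds to the conformal structure $|dz+\mu\,d\bar z|$. In these coordinates the WP metric is constant to first order~\cite{Ah}. Therefore
\[
d\log Z(\mu)=-\,\EE\,\frac{d}{dt}\Big|_{t=0}\|q_t\|\,,
\]
where $q_t=f_t\,(dz+t\mu\,d\bar z)^2$ is the covector at $t\mu$ with the same components as $q=f\,dz^2$. These components are the integrals $\int\mu'f_t$ with $\mu'$ harmonic, so $\dot f\,dz^2$ is orthogonal to~$Q(X)$. The holomorphy of $q_t$ reads $(\bar\p-t\mu\p)f_t=2t(\p\mu)f_t$. Also $\|q_t\|=\int|f_t|(1-t^2|\mu|^2)$. Thus
\[
\bar\p\dot f=\mu\,\p f+2(\p\mu)f\,,\qquad\frac{d}{dt}\Big|_{t=0}\|q_t\|=\re\int_X\frac{\bar f}{|f|}\,\dot f\,.
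\]

In the disc coordinate centered at~$x$, harmonicity gives $\p\mu(0)=0$, so the source term at $x$ is $\mu(0)f_x'(0)$. The Poincar\'e series of $dz^2/(\pi z)$ converges in~$L^1$ and is a fundamental solution of $\bar\p$ with pole at~$x$. It is orthogonal to $Q(X)$, as one sees by unfolding and integrating over circles. So $\dot f$ is the superposition of these fundamental solutions. Since $dA$ is four times the Euclidean area element at~$0$, unfolding gives
\[
|d\log Z(\mu)|\le\int_X|\mu(x)|\,\bigl|\EE\,T(f_x)\bigr|\,dA(x)\,,\qquad T(f):=\frac{f'(0)}{4\pi}\int_\DD\frac{\overline{f(z)}}{|f(z)|}\,\frac{d^2z}{z}\,.
\]

We have $|T(f)|\le|f'(0)|/2$, so $|\EE\,T(f_x)|\le Cw(x)$ by Lemma~\ref{thin}. The function~$T$, with $T(0)=0$, is continuous for locally uniform convergence, and it is multiplied by $e^{2i\vartheta}$ under $f(z)\mapsto f(e^{i\vartheta}z)$. By Proposition~\ref{local} and the second moment bound in its proof, $\EE\,T(f_x)\to0$ as $\iota(x)\to\infty$. So we can take for $\theta(r)$ the supremum of $|\EE\,T(f_x)|$ over all $(X,x)$ with $\iota(x)\ge r$. The theorem is proved.
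\end{proof}

\section{Short multicurves and the MV volumes}\label{sec3}

The aim of this section is to prove Proposition~\ref{good}. We follow the scheme of~\cite{Mi}, with the integration formula replaced by two inequalities, Lemmas~\ref{pinch} and~\ref{flow}.

Let $m$ be the measure on $\M_{g,n}$ obtained by pushing forward $e^{-\|q\|}$ times the symplectic volume. Let $V_{g,n}$ be its total mass, with $V_{0,3}=1$. Thus $\PP_g=m/V_{g,0}$.

\begin{lemma}\label{volumes}
There is $K>0$ such that, with $\chi=2g-2+n>0$,
\[
V_{g,n}\le C^{n+1}K^\chi\,\Gamma(\chi-\tfrac12)\,,\qquad V_{g,0}\ge c\,K^{2g-2}\,\Gamma(2g-\tfrac52)\,.
\]
\end{lemma}

\begin{proof}
As in~\cite{YZZ}, write
\[
{\rm Vol}\,\Q_{g,n}=2^{2g+1}\,\frac{\pi^{6g-6+2n}(4g-4+n)!}{(6g-7+2n)!}\;a_{g,n}\,.
\]
Put $d=6g-6+2n$. In the standard normalization~\cite{DGZZ} the zeros are labeled, and ${\rm Vol}\,\Q_{g,n}$ is $d\,(4g-4+n)!$ times the symplectic volume of $\{\|q\|\le1\}$, up to a factor of the form $c_1c_2^gc_3^n$. On the other hand, $V_{g,n}$ is $d!$ times that volume. So $V_{g,n}$ and $a_{g,n}$ differ by a factor of the same form, and it suffices to estimate~$a_{g,n}$.

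Aggarwal's theorem ${\rm Vol}\,\Q_{g,0}\sim\frac4\pi(\frac83)^{4g-4}$ \cite{A} and Stirling's formula give $a_{g,0}\asymp K^{2g-2}\Gamma(2g-\frac52)$ for some~$K$. For $g\ge2$ one has (\cite{CMS}, \cite[Proposition~1]{YZZ})
\[
a_{g,n}=\sum_{j=0}^gC_{g,j}\prod_{i=0}^{n-1}(5g-5-j+2i)\,,
\]
where the Hodge integrals $C_{g,j}$ are nonnegative by Kazarian's recursion~\cite{K,YZZ}. Hence $a_{g,n}\le a_{g,0}\prod_{i<n}(5g-5+2i)$, which gives the claim. For $g\le1$ it follows from $a_{0,n}=(2n-7)!!$ and $24\,a_{1,n}=2^{n-1}(n-1)!+(2n-3)!!$, see~\cite{YZZ}.
\end{proof}

From now on $g$ is large. Let $\gamma$ be a simple multicurve with distinct components $\gamma_1,\dots,\gamma_b$, of lengths $\ell_1,\dots,\ell_b$ and total length~$\ell$. Let $\M_\gamma$ be the quotient of Teichm\"uller space by the mapping classes that fix each oriented~$\gamma_i$, and let $m(\gamma,L)$ be the $m$-measure of $\{\ell\le L\}\subset\M_\gamma$. The probability that $X$ contains a multicurve of the type of $\gamma$ and of length at most $L$ is at most $m(\gamma,L)/V_{g,0}$. We write $V_\gamma$ for the product of the numbers $V_{g',n'}$ over the components of the complement of~$\gamma$.

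We recall two standard facts. Let $\mu$ be a Beltrami differential with $|\mu|\le1$, and let $\alpha_i(\mu)$ be its Euclidean mean over the annular cover~\eqref{annulus} of~$\gamma_i$. Gardiner's formula says that $d\log\ell_i(\mu)=2\re\alpha_i(\mu)$. Next, lift the quasiconformal map with coefficient $t\mu$ to a self-map $F_t$ of the strip in~\eqref{annulus}, fixing both ends and with $\re F_t(0)=0$. By~\cite{AB}, on the square $|\re\zeta|,|\im\zeta|\le1$ the derivative $\dot F$ at $t=0$ exists in $C^0\cap W^{1,2}$, and
\beq\label{ABbound}
\sup|\dot F|+\|\p\dot F\|_{L^2}\le C\,.
\eeq

\begin{lemma}\label{pinch}
There is $c>0$ such that $m(\gamma,L)\le(CL)^b\,V_\gamma$ for all $L\le L_0:=c/\log g$.
\end{lemma}

\begin{proof}
Cut $X$ along $\gamma$ and attach a half-infinite flat cylinder to each boundary circle. This gives a punctured, possibly disconnected, Riemann surface $X_0=\varpi(X)$. By a theorem of Mondello~\cite{Mo}, for fixed boundary lengths this operation is an equivariant diffeomorphism between the Teichm\"uller spaces of bordered and of punctured surfaces. So $X_0$, the lengths $\ell_i$ and the twists $t_i\in[0,\ell_i)$ parametrize~$\M_\gamma$.

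Assume $\ell\le L_0$. We call $\{|\im\zeta|<0.45\pi\}$ the \emph{middle} of the collar of~$\gamma_i$. A \emph{tip} of $X_0$ is an attached cylinder together with the adjacent half of a middle. In the natural coordinate at the puncture, a tip is a disc whose radius is at most $e^{-c/\ell_i}$ times that of the disc bounded by the end of the collar. The larger discs are disjoint, and $q_0\in Q(X_0)$ has at most simple poles. By subharmonicity,
\beq\label{tips}
\int_{\rm tips}|q_0|\le e^{-c/L_0}\,\|q_0\|\,.
\eeq

Let $|\mu|\le1$. The vector field $\xi=\frac{d}{dt}\big|_{t=0}\,\ell_i(0)F_t/\ell_i(t)$ is periodic and satisfies $\bar\p\xi=\mu$. By~\eqref{ABbound} it is bounded for $|\im\zeta|\le1$. Take a cutoff $\eta(\im\zeta)$ supported there and equal to $1$ near~$\gamma_i$, and subtract $\bar\p(\eta\xi)$ from $\mu$ in each collar. This does not change the tangent vector. The new representative vanishes near~$\gamma$, and to first order it fixes each $\gamma_i$ together with its normalized arc length. Extended by zero, it therefore represents~$d\varpi(\mu)$. So $d\varpi(\mu)$ has a representative that is bounded by $C$ and equals $\mu$ outside the tips.

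Consider the map $\Lambda=(d\varpi,\alpha_1,\dots,\alpha_b)$. Let $\mu_0$ be a Beltrami differential on $X_0$ with $|\mu_0|\le1$. Define $\mu$ to be $\mu_0$ outside the middles, and a constant $k_i$ with $|k_i|\le1$ on the middle around~$\gamma_i$. Then $|\alpha_i(\mu)-0.9k_i|\le0.1$. By Brouwer's theorem, the $k_i$ can be chosen so that the $\alpha_i(\mu)$ take any prescribed values of modulus at most~$1/2$. By~\eqref{tips}, $d\varpi(\mu)$ differs from the class of $\mu_0$ by a vector of Teichm\"uller norm at most $Ce^{-c/L_0}$. We choose the constant in $L_0$ so that this is at most~$1/g$. Taking suprema, we obtain
\[
\|\Lambda^*(q_0,z_1,\dots,z_b)\|\ge\Bigl(1-\frac1g\Bigr)\|q_0\|+\frac12\sum_i|z_i|\,.
\]
In particular $\Lambda$ is an isomorphism. Integrate over the cotangent space, and note that $(1-1/g)^{-6g}$ is bounded. We find that the density of $m$ at $X$ is at most $C^b$ times the pull-back by $\Lambda$ of the product of $m$ at $X_0$ and Lebesgue measure on~$\mathbb C^b$.

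The vectors $\p/\p t_j$ preserve $X_0$ and the lengths, and they are represented by bounded Beltrami differentials with disjoint supports. So the matrix $\bigl(\im\alpha_i(\p/\p t_j)\bigr)$ has bounded $\ell^\infty$ operator norm, and its determinant is at most $C^b$ in modulus. Together with Gardiner's formula this yields
\[
dm(X)\le C^b\,dm(X_0)\prod_i\frac{d\ell_i\,dt_i}{\ell_i}\,.
\]
Integration proves the lemma; orbifold factors are absorbed in~$C^b$.
\end{proof}

\begin{lemma}\label{flow}
For every $L>0$ we have $m(\gamma,L)\le e^{CL}\,(2+L\log g)^{Cb}\,V_\gamma$.
\end{lemma}

\begin{proof}
We shorten $\gamma$ by the flow of $-\nabla\ell$, where $\nabla$ is the WP gradient. Our first claim is that the divergence with respect to $m$ satisfies
\beq\label{div}
|{\rm div}_m\nabla\ell|\le C\int_\gamma w\,ds\,.
\eeq
The cotangent lift of $\nabla\ell$ preserves the symplectic volume. By Gardiner's formula its Hamiltonian is $H=\sum_i\ell_i\re a_i(q)$, where $a_i(q)$ is the constant term of $q$ on the annular cover $A_i$ of~$\gamma_i$. So the divergence is, up to sign, the expectation of the Poisson bracket of $H$ and~$\|q\|$. The Hamiltonian flow of $\|q\|$ on the principal stratum is the Teichm\"uller flow~\cite{Ma}. It therefore suffices to bound the derivative $\dot H$ along that flow.

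Take a fixed bump function $\eta$ of integral one supported in $[-\frac12,\frac12]$. Then $\ell_ia_i(q)=\int_{A_i}q\,\eta(\im\zeta)$, where we write $q$ for the coefficient of~$d\zeta^2$. The lifted Teichm\"uller map $F_t$ satisfies $q_t(F_t)(\p F_t)^2=q\cosh^2t$, and its Jacobian is $|\p F_t|^2/\cosh^2t$. Hence
\[
H(t)=\sum_i\re\int_{A_i}q\;\eta(\im F_t)\,\frac{\overline{\p F_t}}{\p F_t}\,.
\]
The derivative of the integrand at $t=0$ is $q\,(\eta'\im\dot F-2i\eta\im\p\dot F)$. This is periodic and independent of the normalization of~$F_t$, so we can apply~\eqref{ABbound} around every point of~$\gamma_i$. We get $|\dot H|\le C\int_\gamma\sup_{d(x,y)\le2}|q|(y)\,ds(x)$, and~\eqref{div} follows from Lemma~\ref{thin}.

Next we use Riera's formula~\cite{R}:
\beq\label{riera}
\|\nabla\ell\|_2^2=\frac2\pi\Bigl(\ell+\sum\Bigl(\cosh d\,\log\frac{\cosh d+1}{\cosh d-1}-2\Bigr)\Bigr)\,.
\eeq
The sum is over ordered pairs of distinct lifts of components of $\gamma$ modulo deck transformations, and $d$ is the distance between the two lifts. Each term is positive, and it is at least $c$ times the length of the part of the first lift that lies within distance $2$ of the second. So $\|\nabla\ell\|_2^2\ge c\int_\gamma n\,ds$, where $n(x)\ge1$ counts the lifts of $\gamma$ within distance $2$ of a lift of~$x$.

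Let $x\in\gamma_i$, and consider a shortest geodesic loop at~$x$. If it is a power of $\gamma_i$, then $1/\iota(x)\le2/\ell_i$. Otherwise its powers move the lift of $\gamma_i$ to distinct lifts, and $n(x)\ge1/\iota(x)$. Thus $w\le n+2/\ell_i$ on~$\gamma_i$, and~\eqref{div} becomes
\beq\label{div2}
|{\rm div}_m\nabla\ell|\le C\bigl(\|\nabla\ell\|_2^2+b\bigr)\,.
\eeq

Pointwise, $|\nabla\ell|(x)\le\frac2\pi\sum\cosh^{-2}d(x,\tilde\gamma)$, summed over the lifts $\tilde\gamma$. By the collar lemma this is bounded on $\{\ell\le L\}$. The Teichm\"uller metric is complete, so the flow of $-\nabla\ell$ exists for all positive times. By Lemma~\ref{pinch} we may assume $L>L_0$. By~\eqref{riera}, at time $t_*=\frac\pi2\log(L/L_0)$ the flow maps $\{\ell\le L\}$ injectively into $\{\ell\le L_0\}$. Along each trajectory $\int\|\nabla\ell\|_2^2\,dt\le L$, so by~\eqref{div2} the Jacobian is at least $e^{-CL-Cbt_*}$. Now Lemma~\ref{pinch} gives the result.
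\end{proof}

\begin{proof}[Proof of Proposition~\ref{good}]
Suppose that the complement of $\gamma$ has components of Euler characteristics $-\chi_1,-\chi_2,\dots$. By Lemma~\ref{volumes},
\beq\label{ratio}
\frac{V_\gamma}{V_{g,0}}\le C^b\,\frac{\prod_j\Gamma(\chi_j-\frac12)}{\Gamma(2g-\frac52)}\,.
\eeq
We also have the elementary bounds
\beq\label{gamma}
\frac{\Gamma(k-\frac12)\,\Gamma(\chi-k-\frac12)}{\Gamma(\chi-\frac12)}\le C\binom\chi k^{-1}\quad(0<k<\chi)\,,\qquad\sum_{k=1}^{\chi-1}\binom\chi k^{-1}\le\frac C\chi\,.
\eeq
Hence the sum of~\eqref{ratio} over all types of simple closed curves is bounded, and Lemma~\ref{pinch} gives $\PP_g(\sys<2\delta)=O(\delta)$.

If $\gamma$ bounds a pair of pants or a one-holed torus, then $b\le3$ and some $\chi_j$ equals~$1$. By~\eqref{gamma}, the sum of~\eqref{ratio} over these types is $O(1/g)$. So Lemma~\ref{flow} gives $\PP_g(\tau<2c_0\log g)=O(g^{-1/2})$ if $c_0$ is small enough.

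Finally, let $H(X)$ be the infimum of $\ell/(2\pi k)$ over the multicurves that cut $X$ into two connected pieces, where $2\pi k$ is the smaller of the two areas. The Cheeger constant is at least $H/(H+1)$ by~\cite[Proposition~4.7]{Mi}. So if $H\ge\delta^3$, Cheeger's inequality gives $\la_1\ge\delta^6/16\ge2\delta^7$.

Suppose instead that $H<\delta^3$ and $\sys\ge2\delta$. Then for some $k\le g-1$ there is such a multicurve with $\ell\le2\pi k\delta^3$, and hence with $b\le\pi k\delta^2$. Its type is determined by $k$ and~$b$. For large $g$, Lemma~\ref{flow}, \eqref{ratio} and~\eqref{gamma} bound the probability of this event by
\[
\sum_{k=1}^{g-1}k\,e^{Ck\delta^2\log g}\binom{2g-2}k^{-1}\le\;\sum_{k=1}^{g-1}k\Bigl(\frac{1.1\,k}{2g-2}\Bigr)^k=O(1/g)\,.
\]
The proposition is proved.
\end{proof}

\section{Asymptotics of the first eigenvalue}\label{sec4}

In this section we make~\eqref{informal} precise and prove Theorem~\ref{main}. Fix $0<\e<1/8$; constants may now depend on~$\e$. Put
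\[
\beta=10^{-4}c_0\sqrt\e\,,\qquad\delta=g^{-\beta}\,,\qquad\G=\{\sys\ge\delta,\ \tau\ge c_0\log g,\ \la_1\ge\delta^7\}\subset\M_g\,.
\]
Let $\varphi_j$ be an orthonormal basis of real eigenfunctions of~$\Delta$, and put $\omega_j=2\p\varphi_j$. We normalize the norm of $(1,0)$-forms so that $|\omega_j|=|d\varphi_j|$; then $\|\omega_j\|_2^2=\la_j$. An index $j$ is \emph{low} if $\la_j\le\frac14-\frac\e2$, and \emph{high} otherwise. There are at most $4g$ low indices~\cite{Bu}.

We begin by showing that low eigenfunctions are spread out. The argument is of a known type, see~\cite{GLST,MT}.

\begin{lemma}\label{deloc}
Let $X\in\G$ and $Y=\{\iota<3\log(1/\delta)\}\subset X$. Then
\[
\sup_X\sum_{j\ \rm low}|\omega_j|^2\le C\delta^{99}\,,\qquad\int_Y\bigl(\varphi_j^2+|\omega_j|^2\bigr)\,dA\le C\delta^{96}\quad(j\ {\rm low})\,.
\]
\end{lemma}

\begin{proof}
Put $r=c_0\log g/100$. By~\cite{MT}, the deck transformations that move a given point by less than $\tau/4$ lie in a cyclic group. This applies to displacements up to~$6r$.

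Let $S$ be the operator of integration over balls of radius $r$ in the universal cover. Its kernel on $X$ is at most $Cr/\delta$, and its rows have integral at most $Ce^r$. For low~$j$, write $\la_j=s(1-s)$ with $2s-1\ge\sqrt{2\e}$. The spherical function satisfies $P_{s-1}(\cosh t)\ge e^{(s-1)t}$, so $S\varphi_j=h_j\varphi_j$ with $h_j\ge ce^{sr}$. Bessel's inequality gives
\[
\sum_{j\ \rm low}\varphi_j(x)^2\le Cr\delta^{-1}e^{-\sqrt{2\e}\,r}\le C\delta^{99}\,.
\]

Let $R=3\log(1/\delta)+1\le r$ and $Y'=\{\iota<R\}$. Fix a lift $\tilde x$ of a point of~$Y'$. Every point of the preimage of $Y'$ within distance $2r$ of $\tilde x$ is moved by less than $2R$ by a nontrivial element of one and the same cyclic group. Its distance $d$ to the axis of that group therefore satisfies $\cosh d\le Ce^R/\delta$. These points fill an area at most $Cre^R/\delta$. On the universal cover the kernel of $S^2$ is at most $Ce^r$, so Schur's test gives $\|1_{Y'}S\|^2=\|1_{Y'}S^21_{Y'}\|\le Cre^r\delta^{-4}$. Dividing by $h_j^2$, we get $\int_{Y'}\varphi_j^2\,dA\le C\delta^{96}$.

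The bounds for $\omega_j$ follow, because $|\omega_j|^2(x)$ is at most $C$ times the integral of $\varphi_j^2$ over the unit ball around a lift of~$x$.
\end{proof}

Let $\Pi$ be the $L^2$ projection onto holomorphic quadratic differentials, and let $B(x)=\Pi(x,x)$. Let $\Box=(2\p)(2\p)^*$ be the Laplacian on $(1,0)$-forms. On $X$ it has an orthonormal eigenbasis consisting of holomorphic forms, with eigenvalue~$0$, and of the forms $\omega_j/\sqrt{\la_j}$, $j\ge1$, with eigenvalue~$\la_j$. On the disc its spectrum is $\{0\}\cup[\frac14,\infty)$. The square root in~\eqref{informal} comes from the following identity.

\begin{lemma}\label{identity}
Let $0<\la<1/4$, and let $G_\la$ be the kernel of $\la(\Box-\la)^{-1}$ on~$\DD$. If $\varphi$ is a bounded solution of $\Delta\varphi=\la\varphi$ on $\DD$ and $\omega=2\p\varphi$, then
\[
\int_\DD\Pi(x,y)\,\overline{G_\la(x,y)}\,\omega(y)\,dA(y)=-\frac{\sqrt{1-4\la}}{4\pi}\;\omega(x)\,.
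\]
\end{lemma}

\begin{proof}
Both kernels are square integrable in~$y$, so the integral converges. Take $x=0$, use geodesic polar coordinates $(r,\vartheta)$ and the unit frames positively proportional to $dz$ and~$dz^2$, and put $t=\cosh r$. Then $dA=dt\,d\vartheta$ and $\Pi(0,y)=3/(\pi(t+1)^2)$.

Write $\la=s(1-s)$ with $\frac12<s<1$. In terms of Legendre functions, put $u=(t-1)P_{s-1}'$ and $v=(t-1)Q_{s-1}'$. Legendre's equation gives
\beq\label{ode}
-(t+1)u'=\la P_{s-1}+u\,,\qquad u''=-\frac{2u'}{t+1}-\frac{\la u}{t^2-1}\,,
\eeq
and the same equations hold for $v$ and~$Q_{s-1}$.

In our frame $2\p=e^{-i\vartheta}(\p_r-i\p_\vartheta/\sinh r)$. The Fourier mode $e^{i\vartheta}$ of $\varphi$ is a multiple of $e^{i\vartheta}\sinh r\,P'_{s-1}(t)$, which $2\p$ sends to $(t+1)u'$. Since $2u'(1)=-\la$, the mean of $\omega$ over the circle of radius $r$ is $-(t+1)u'\,\omega(0)/\la$.

In the same way, $-(t+1)v'=\la Q_{s-1}+v$ is annihilated by $\Box-\la$ away from~$0$. It is square integrable and equals $-\la\log r+O(1)$ near~$0$. Hence $G_\la(0,y)=-(t+1)v'/(2\pi)$. The integral in the lemma is therefore
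\[
\frac{3\,\omega(0)}{\pi\la}\int_1^\infty u'v'\,dt\,.
\]
By~\eqref{ode}, $u'v'$ is the derivative of
\[
W=\frac{t+2}6\bigl((t^2-1)u'v'+\la uv\bigr)+\frac{t^2-1}{12}\,(uv)'-\frac{uv}6\,.
\]
This function vanishes at $t=1$. As $t\to\infty$, the functions $P_{s-1}$ and $Q_{s-1}$ behave like multiples of $t^{s-1}$ and $t^{-s}$, with product asymptotic to $1/((2s-1)t)$. So $t\,uv\to\la/(2s-1)$ and $t^2u'v'\sim\la uv$, and we get
\[
W(\infty)=\frac\la{2s-1}\Bigl(\frac\la3-\frac1{12}\Bigr)=-\frac{\la(2s-1)}{12}\,.
\]
Since $2s-1=\sqrt{1-4\la}$, the lemma is proved.
\end{proof}

We now transfer this identity to a closed surface.

\begin{lemma}\label{high}
There is an admissible function $\theta$, depending only on~$\e$, such that on every closed surface $|B-\frac3{4\pi}|\le\theta(\iota)$, and for $0<\la_i\le\frac14-\e$,
\[
\sum_{j\ \rm high}\frac{\|\Pi(\omega_i\omega_j)\|_2^2}{\la_j-\la_i}\le\int_X\Bigl(B-\frac{\sqrt{1-4\la_i}}{4\pi}+\theta(\iota)\Bigr)|\omega_i|^2\,dA\,.
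\]
\end{lemma}

\begin{proof}
Write $\la=\la_i$ and $\omega=\omega_i$, and put
\[
k(y)=\frac{y}{\max(y,\frac14-\frac\e2)-\la}-1\,.
\]
Let $e$ run over the eigenbasis of~$\Box$, with eigenvalues~$y_e$. Since $1+k\ge0$, the sum in the lemma is at most
\beq\label{trace}
\sum_e\bigl(1+k(y_e)\bigr)\|\Pi(\omega e)\|_2^2=\int_XB\,|\omega|^2\,dA+\langle J\omega,\omega\rangle\,,
\eeq
where $J$ has the kernel $\Pi(x,y)\,\overline{k(\Box)(x,y)}$. On the spectrum of the disc we have $k(y)=\la/(y-\la)$. Let $J_0$ be the operator on $X$ obtained by periodizing the kernel of Lemma~\ref{identity}. Then $J_0\omega=-\sqrt{1-4\la}\,\omega/(4\pi)$. Both $J$ and $J_0$ are Hermitian, so it suffices to prove
\beq\label{rows}
\int_X|J(x,y)-J_0(x,y)|\,dA(y)\le\theta(\iota(x))\,.
\eeq

We have $|k(y)|\le C/(1+y)$. Elliptic estimates on a unit ball of the universal cover then show that the rows at $x$ of the kernels of $k(\Box)$ and $\Pi$ have squared $L^2$ norm at most~$Cw(x)$. So the left-hand side of~\eqref{rows} is at most~$Cw(x)$.

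It remains to show that, as $\iota(x)\to\infty$, these two rows converge in $L^2$ to the corresponding rows on the disc. Here we identify the balls of radius $\iota(x)$, and require the norm outside them to tend to zero. If $h(\xi^2)$ has a smooth compactly supported Fourier transform, finite propagation speed shows that the rows of $h(\Box)$ on $X$ and on $\DD$ coincide once $\iota(x)$ is large. For $\iota(x)\ge1$, the local Weyl bound says that the spectral measure of $\Box$ at $x$ gives mass at most $C(1+y)$ to~$[0,y]$. Hence, for any~$h$, the row of $h(\Box)$ has norm at most $C\sup_y(1+y)^{3/4}|h(y)|$. In this weighted norm the functions~$k$, for $0\le\la\le\frac14-\e$, form a compact set of limits of functions of the first kind. This proves the convergence for $k(\Box)$, uniformly in~$\la$.

The same argument applies to~$\Pi$. Indeed, by the Bochner--Kodaira identity the nonzero spectrum of $\bar\p^*\bar\p$ on quadratic differentials is bounded below by a positive absolute constant. So $\Pi$ is a fixed continuous compactly supported function of this operator. The Cauchy--Schwarz inequality now gives~\eqref{rows}. The bound for $B$ follows as well, since $B(x)$ is the squared norm of the row of~$\Pi$.
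\end{proof}

Put $p=\lceil1/\beta\rceil$ and define
\[
f(\la)=\bigl(\tfrac14-\e-\la\bigr)_+^p\,,\qquad U(X)=\sum_{i\ge1}f(\la_i)\,,\qquad\LL=\Delta_{\rm WP}+\langle\nabla\log Z,\nabla\,\cdot\,\rangle\,.
\]
The function $U$ is of class~$C^2$, and $\LL$ is the divergence of the WP gradient with respect to~$\PP_g$.

\begin{prop}\label{drift}
For large $g$ we have, on~$\G$,
\[
\LL U\le\sum_{i\ge1}\la_i\bigl(\sqrt\e\,f'(\la_i)+C\delta^{99}f''(\la_i)\bigr)\,,\qquad\|\nabla U\|_2\le C\delta^{49}\sum_{i\ge1}|f'(\la_i)|\,.
\]
\end{prop}

\begin{proof}
Let $\mu$ be harmonic. For the conformal structure $|dz+t\mu\,d\bar z|$, the Dirichlet energy of a real function $\varphi$, with $\omega=2\p\varphi$, is
\beq\label{energy}
\int_X|\omega|^2\,dA-2t\re\int_X\mu\,\omega^2+2t^2\int_X|\mu|^2|\omega|^2\,dA+O(t^3)\,.
\eeq
By results of Ahlfors~\cite{Ah} and Wolpert~\cite{W}, the hyperbolic area element of this conformal structure is
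\[
\bigl(1+t^2(D|\mu|^2-|\mu|^2)+O(t^3)\bigr)\,dA\,,\qquad D:=2(\Delta+2)^{-1}\,.
\]
So $\nabla U$ is the harmonic Beltrami differential conjugate to $-2\sum_if'(\la_i)\,\Pi(\omega_i^2)$, and the bound for its norm follows from Lemma~\ref{deloc}.

Let $f_{ij}=(f'(\la_i)-f'(\la_j))/(\la_i-\la_j)$, read as $f''(\la_i)$ when $\la_i=\la_j$. Second order perturbation theory gives
\begin{align*}
\frac{d^2U}{dt^2}\Big|_{t=0}={}&\sum_if'(\la_i)\int_X\Bigl(4|\mu|^2|\omega_i|^2+2\la_i\bigl(|\mu|^2-D|\mu|^2\bigr)\varphi_i^2\Bigr)dA\\
&+\sum_{i,j}f_{ij}\Bigl(2\re\int_X\mu\,\omega_i\omega_j\Bigr)^2\,.
\end{align*}
The index $0$ does not contribute, because $\omega_0=0$. Let $\mu_a$ be a unitary basis of the harmonic Beltrami differentials, so that $\sum_a|\mu_a|^2=B$. The WP metric is constant to first order in Bers coordinates. Summing over the directions $\mu_a$ and $i\mu_a$, we therefore obtain
\beq\label{laplace}
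\Delta_{\rm WP}U=\sum_if'(\la_i)\int_X\bigl(8B|\omega_i|^2+4\la_i(B-DB)\varphi_i^2\bigr)dA+4\sum_{i,j}f_{ij}\|\Pi(\omega_i\omega_j)\|_2^2\,.
\eeq

We split the double sum. Pairs of high indices give zero. For pairs of low indices we use $0\le f_{ij}\le f''(\la_i)+f''(\la_j)$ and $\|\Pi(\omega_i\omega_j)\|_2\le\|\omega_i\omega_j\|_2$. By Lemma~\ref{deloc} they contribute at most $C\delta^{99}\sum_i\la_if''(\la_i)$. The mixed pairs contribute $8\sum_i|f'(\la_i)|$ times the sum in Lemma~\ref{high}. When we insert the bound of that lemma, the terms $8B|\omega_i|^2$ cancel, since $f'\le0$. The term $d\log Z(\nabla U)$ is estimated by Theorem~\ref{density}. Altogether
\beq\label{almost}
\LL U\le\sum_i|f'(\la_i)|\Bigl(-\frac2\pi\la_i\sqrt{1-4\la_i}+\int_XE\,\bigl(|\omega_i|^2+\la_i\varphi_i^2\bigr)dA\Bigr)+C\delta^{99}\sum_i\la_if''(\la_i)\,.
\eeq
Here $E=C\,(1+D+|\Pi|)\,\theta(\iota)$ with $\theta$ admissible, and $|\Pi|$ is the operator whose kernel on the disc is $|\Pi(x,y)|$. We have used $D1=1$, and the fact that the kernel of $\Pi$ on $X$ is the periodization of the one on~$\DD$.

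On the disc, the kernels of $D$ and $|\Pi|$ are integrable and are $O(e^{-2d(x,y)})$ at infinity. Their mass beyond distance $2\log(1/\delta)$ is thus $O(\delta^2)$. Within that distance of a point outside~$Y$ we have $\iota\ge\log(1/\delta)$. Consequently $E\le C/\delta$ everywhere, and outside~$Y$,
\[
E\le C\,\theta(\log(1/\delta))+C\delta=o(1)\qquad(g\to\infty)\,.
\]
By Lemma~\ref{deloc}, the integral in~\eqref{almost} is at most $o(1)\la_i+C\delta^{95}$. This is $o(1)\la_i$, because $\la_i\ge\delta^7$. Finally, $\frac2\pi\sqrt{1-4\la_i}\ge\frac4\pi\sqrt\e$ whenever $f'(\la_i)\ne0$, and $\frac4\pi>1$. The proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $y_i=(\frac14-\e-\la_i)_+$, and consider the first sum in Proposition~\ref{drift}. If $y_i\ge\delta^{98}$, its $i$-th term is at most $-c\,\delta^7y_i^p$ for large~$g$. If $y_i<\delta^{98}$, both this term and $y_i^p$ are $O(\delta^{98(p-1)})=O(g^{-2})$. At most $4g$ of the $y_i$ are nonzero, so
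\[
\LL U\le-c\,\delta^7U+C/g\quad\text{on }\G\,.
\]
By H\"older's inequality, $\sum_iy_i^{p-1}\le(4g)^{1/p}U^{1-1/p}\le C\delta^{-1}(U+\e^p)$. Since the logarithm is concave, the function $\Phi=\log(U+\e^p)$ satisfies on $\G$
\beq\label{Phi}
\LL\Phi\le-c\,\delta^7\,\frac U{U+\e^p}+\frac Cg\,,\qquad\|\nabla\Phi\|_2\le C\delta^{48}\,.
\eeq

In the direction of a harmonic~$\mu$, the functions $\log\sys$, $\log\tau$ and $\log\la_1$ vary at rate at most $2\sup|\mu|$, by Gardiner's formula and~\eqref{energy}. On $\G$ we have $\sup|\mu|^2\le\sup B\cdot\|\mu\|_2^2\le C\delta^{-1}\|\mu\|_2^2$. Hence there is a Lipschitz function $\Psi:\M_g\to[0,1]$ that is supported in~$\G$, equals $1$ where~\eqref{goodeq} holds, and satisfies $\|\nabla\Psi\|_2\le C/\delta$. Its support is compact by Mumford's criterion, so
\[
\int\Psi\,\LL\Phi\;d\PP_g=-\int\langle\nabla\Psi,\nabla\Phi\rangle\,d\PP_g\,.
\]
Inserting~\eqref{Phi}, we obtain
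\[
\int\Psi\,\frac U{U+\e^p}\;d\PP_g\le C\delta^{-7}\bigl(\delta^{47}+g^{-1}\bigr)\le C\delta^{40}\,.
\]
If $\la_1\le\frac14-2\e$, then $U\ge\e^p$ and the fraction is at least~$1/2$. Together with Proposition~\ref{good} this gives
\[
\PP_g\bigl(\la_1\le\tfrac14-2\e\bigr)=O(g^{-\beta})\,.
\]
Since $\e$ was arbitrary, the theorem is proved.
\end{proof}

\begin{remark}
We have treated the principal stratum of holomorphic quadratic differentials. The linear structure of the fibers $Q(X)$ is essential in Section~\ref{sec2}, and we do not know whether the analogue of Theorem~\ref{main} holds for the other non-hyperelliptic components of strata.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{A} A. Aggarwal, Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials. Invent. Math. 226 (2021).
\bibitem{Ah} L. Ahlfors, Some remarks on Teichm\"uller's space of Riemann surfaces. Ann. of Math. 74 (1961).
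\bibitem{AB} L. Ahlfors, L. Bers, Riemann's mapping theorem for variable metrics. Ann. of Math. 72 (1960).
\bibitem{AM} N. Anantharaman, L. Monk, Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps I, II. arXiv:2304.02678, arXiv:2502.12268.
\bibitem{BRV} L. Bowen, K. Rafi, H. Vallejos, Benjamini--Schramm limits of high genus translation surfaces. Preprint (2025).
\bibitem{Bz} S. Buchholz, Phase transitions for a class of gradient fields. Probab. Theory Related Fields 179 (2021).
\bibitem{Bu} P. Buser, Geometry and spectra of compact Riemann surfaces. Birkh\"auser, 1992.
\bibitem{CMS} D. Chen, M. M\"oller, A. Sauvaget, Masur--Veech volumes and intersection theory: the principal strata of quadratic differentials. Duke Math. J. 172 (2023).
\bibitem{DGZZ} V. Delecroix, \'E. Goujard, P. Zograf, A. Zorich, Masur--Veech volumes, frequencies of simple closed geodesics, and intersection numbers of moduli spaces of curves. Duke Math. J. 170 (2021).
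\bibitem{ENT} A. Eskenazis, P. Nayar, T. Tkocz, Gaussian mixtures: entropy and geometric inequalities. Ann. Probab. 46 (2018).
\bibitem{F} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems. Mem. Amer. Math. Soc. 195 (2008).
\bibitem{GLST} C. Gilmore, E. Le Masson, T. Sahlsten, J. Thomas, Short geodesic loops and $L^p$ norms of eigenfunctions on large genus random surfaces. Geom. Funct. Anal. 31 (2021).
\bibitem{HT} U. Haagerup, S. Thorbj{\o}rnsen, A new application of random matrices: ${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group. Ann. of Math. 162 (2005).
\bibitem{HMT} W. Hide, D. Macera, J. Thomas, Spectral gap with polynomial rate for Weil--Petersson random surfaces. Preprint (2025).
\bibitem{HM} W. Hide, M. Magee, Near optimal spectral gaps for hyperbolic surfaces. Ann. of Math. 198 (2023).
\bibitem{KR} S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities I. J. Multivariate Anal. 10 (1980).
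\bibitem{K} M. Kazarian, Recursion for Masur--Veech volumes of moduli spaces of quadratic differentials. J. Inst. Math. Jussieu 21 (2022).
\bibitem{LW} M. Lipnowski, A. Wright, Towards optimal spectral gaps in large genus. Ann. Probab. 52 (2024).
\bibitem{MPH} M. Magee, D. Puder, R. van Handel, Strong convergence of uniformly random permutation representations of surface groups. Preprint (2025).
\bibitem{Ma} H. Masur, The Teichm\"uller flow is Hamiltonian. Proc. Amer. Math. Soc. 123 (1995).
\bibitem{MRR} H. Masur, K. Rafi, A. Randecker, Lengths of saddle connections on random translation surfaces of large genus. Preprint.
\bibitem{Mi} M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus. J. Differential Geom. 94 (2013).
\bibitem{Mo} G. Mondello, Riemann surfaces with boundary and natural triangulations of the Teichm\"uller space. J. Eur. Math. Soc. 13 (2011).
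\bibitem{MT} L. Monk, J. Thomas, The tangle-free hypothesis on random hyperbolic surfaces. Int. Math. Res. Not. (2022).
\bibitem{R} G. Riera, A formula for the Weil--Petersson product of quadratic differentials. J. Anal. Math. 95 (2005).
\bibitem{SW} Y. Shen, Y. Wu, Nearly optimal spectral gaps for random Belyi surfaces. arXiv:2511.02517.
\bibitem{W} S. Wolpert, Chern forms and the Riemann tensor for the moduli space of curves. Invent. Math. 85 (1986).
\bibitem{WX} Y. Wu, Y. Xue, Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\e$. Geom. Funct. Anal. 32 (2022).
\bibitem{YZZ} D. Yang, D. Zagier, Y. Zhang, Masur--Veech volumes of quadratic differentials and their asymptotics. J. Geom. Phys. 158 (2020).
\end{thebibliography}
\end{document}
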